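# Exponential growth of free loop space homology in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a simply connected finite complex. We prove that, over any field, the homologies of the free loop space $LX$ and of the based loop space $\Omega X$ have the same exponential growth rate. This rate exists as a limit, and it vanishes only when the growth is polynomial. Over $\mathbb Q$ this proves Vigué-Poirrier's conjecture, with the optimal exponent. Over $\mathbb F_p$ it also establishes the elliptic–hyperbolic dichotomy for $\Omega X$. We give applications to closed geodesics and Reeb orbits.

## 1. Introduction

The homology of the free loop space of a closed manifold $M$ forces the existence of closed geodesics. Through the filtered Viterbo isomorphism of Cieliebak, Hingston and Oancea [CHO], it also forces closed Reeb orbits on $S^*M$. This paper determines how fast that homology grows.

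Fix a field $\Bbbk$ and write
$$b_i(Y)=\dim H_i(Y;\Bbbk),\qquad \beta_T(Y)=\sum_{i\le T}b_i(Y),\qquad \gamma(Y)=\limsup_{T\to\infty}\frac{\log\beta_T(Y)}{T}.$$

### Previous results

Let $X$ be a simply connected finite complex.

*Based loops.* Over $\mathbb Q$, the numbers $\beta_T(\Omega X)$ grow polynomially if $\pi_*X\otimes\mathbb Q$ is finite-dimensional. Otherwise $X$ is called rationally hyperbolic, and they grow exponentially [FH, FHT4]. Over $\mathbb F_p$, Félix, Halperin and Thomas proved that the growth is either polynomial or at least $K^{\sqrt T}$ for some $K>1$ [FHT1]. Exponential growth was left open.

*Free loops.* Gromov expected $H_*(LM)$ to grow exponentially for almost all $M$. In 1984 Vigué-Poirrier conjectured that $H_*(LX;\mathbb Q)$ grows exponentially whenever $X$ is rationally hyperbolic [V]. This was proved for wedges of spheres [V], for coformal spaces and nontrivial connected sums [La], and for further families given by fibrations and inert cell attachments [FHT5, HT]. For their families, [FHT5, HT] prove the stronger property of *good exponential growth*, which amounts to $\frac1T\log\beta_T(LX)\to\gamma(\Omega X)$.

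*Unbounded Betti numbers.* If the algebra $H^*(X;\Bbbk)$ needs at least two generators, the $b_i(LX)$ are known to be unbounded for $\Bbbk=\mathbb Q$ [VS], for formal spaces and in large characteristic [HV], and for manifolds whose based loop homology grows polynomially [JM]. Proofs in general, by other methods, have been announced in the preprints [Sa, Nd]. We do not use them.

### New results

**Theorem 1.** *Let $X$ be a simply connected finite CW complex and $\Bbbk$ any field.*

1. *The following limits exist, are finite, and are equal:*
$$\lim_{T\to\infty}\frac{\log\beta_T(LX)}T=\lim_{T\to\infty}\frac{\log\beta_T(\Omega X)}T .$$
2. *If their value is zero, then $\beta_T(\Omega X)$ and $\beta_T(LX)$ are bounded by a polynomial in $T$.*

*In particular, Vigué-Poirrier's conjecture holds: the free loop space of every rationally hyperbolic simply connected finite complex has good exponential growth.*

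The comparison of exponents does not require $X$ to be finite.

**Theorem 2.** *For every simply connected CW complex $X$ of finite type and every field, $\gamma(LX)=\max\{\gamma(X),\gamma(\Omega X)\}$.*

**Corollary 3.** *Let $M$ be a closed simply connected manifold of dimension at least two.*

1. *Suppose that $H_*(\Omega M;\Bbbk)$ does not have polynomial growth for some field $\Bbbk$, for example that $M$ is rationally hyperbolic. Then every nondegenerate contact form for the standard contact structure on $S^*M$ has at least $e^{c\ell}$ simple closed Reeb orbits of period at most $\ell$, for some $c>0$ and all large $\ell$. This applies to the closed geodesics of every bumpy Riemannian or Finsler metric.*
2. *For every field $\Bbbk$, the sequence $b_i(LM)$ is bounded if and only if $H^*(M;\Bbbk)$ is generated by one element.*
3. *Unless $H^*(M;\mathbb Z)\cong\mathbb Z[x]/(x^{m+1})$, every Riemannian or Finsler metric on $M$ has infinitely many geometrically distinct closed geodesics.*

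Parts 2 and 3 give an independent proof, for manifolds, of the statements announced in [Sa, Nd]. The exceptions in part 3 include the simply connected compact rank one symmetric spaces, whose Riemannian metrics are treated in the recent preprints [OA, CDZ].

### Method

We compare $LX$ with the free loop space of the $d$-connected cover of $X$. The cost of this comparison is governed by the homotopy groups of $X$ in degrees at most $d$. In return, the homotopy groups in degrees between $d$ and $2d$ produce cohomology classes with independent products. Under exponential growth the gain exceeds the cost. A comparison along a fixed fibration appears in [FHT5]. Here the fibration varies with the degree.

For the dichotomy in characteristic $p$ we adapt the counting argument of Félix and Halperin [FH]. Sullivan models are replaced by a filtered $E_\infty$-algebra.

Sections 2 and 3 contain the complete proof of Vigué-Poirrier's conjecture. Sections 4 and 5 are needed only in positive characteristic.

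From now on $\Bbbk$ is a prime field, which loses no generality. We write $P_Y(t)=\sum b_i(Y)t^i$. For $0<t<1$ this series converges if $t<e^{-\gamma(Y)}$ and diverges if $t>e^{-\gamma(Y)}$.

## 2. Connected covers

Let $X$ be simply connected and of finite type. Write $X[d]$ for its $d$-th Postnikov section, and $X\langle d\rangle$ for the homotopy fibre of $X\to X[d]$. Put
$$R_d(t)=\sum_{i\le d}\dim(\pi_iX\otimes\Bbbk)\,t^i\qquad(d\le\infty).$$
In Sections 2 and 3, the positive constants $C,c$ are independent of $d$, and uniform for $t$ in compact subsets of $(0,1)$.

By Borel's theorem [MM, Theorem 7.11], the cohomology of a connected loop space of finite type is a tensor product of algebras with one generator. Let $q_w$ be the number of these generators in $H^w(\Omega X)$. Then
$$\prod_w(1+t^w)^{q_w}\le P_{\Omega X}(t)\le\prod_w(1-t^w)^{-q_w}.\tag{2.1}$$
So, for $0<t<1$, the series $P_{\Omega X}(t)$ converges if and only if $\sum q_wt^w$ does.

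**Lemma 2.1.** *If $Y$ is a connected loop space of finite type, then*
$$\log P_Y(t)\le C\sum_j\dim(\pi_jY\otimes\Bbbk)\,t^j,$$
*with $C$ independent of $Y$.*

*Proof.* The Postnikov tower of $Y$ is principal, so $P_Y\le\prod_jP_{K(\pi_jY,j)}$. It suffices to prove $\log P_{K(\pi,j)}(t)\le Ct^j$ for cyclic $\pi$ with $\pi\otimes\Bbbk\ne0$. This is clear over $\mathbb Q$.

Over $\mathbb F_p$, by Cartan and Serre, $H^*(K(\pi,j))$ is generated as an algebra by Steenrod operations on at most two classes, of degrees $j$ and $j+1$. Hence
$$\log P_{K(\pi,j)}(t)\le \frac{2t^ja(t)}{1-t},$$
where $a(t)$ is the Poincaré series of the Steenrod algebra. By Milnor's description of its dual, $a(t)$ converges for $t<1$. ∎

Apply the lemma to $\Omega X$. Apply it also to $\Omega(X[w+1])$, whose cohomology agrees with that of $\Omega X$ through degree $w$. Using (2.1) and the inequality $\log(1+x)\ge x/2$ on $[0,1]$, we get
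$$\log P_{\Omega X}(t)\le CR_\infty(t),\qquad q_wt^w\le CR_{w+1}(t).\tag{2.2}$$

A tilde denotes a universal cover.

**Lemma 2.2.** *There are constants $C,r$ such that $b_j(\widetilde{LX})\le C(j+1)^r\,b_j(LX)$ for all $j$.*

*Proof.* The group $\pi_1LX=\pi_1\Omega X=\pi_2X$ is finitely generated and abelian. So $\widetilde{LX}\to LX$ is a finite composite of coverings $E'\to E$ with deck group $\mathbb Z$ or $\mathbb Z/\ell$, where $\ell$ is prime. Let $g$ generate such a deck group.

The space $E'$ fibres over $X$, and its fibre is a connected cover of $\Omega X$. Deck transformations of a connected cover of a connected topological group are homotopic to the identity. So $g$ acts trivially on the $E^2$-page of the Serre spectral sequence, and $(g-1)^{j+1}=0$ on $H_j(E')$. There are three cases.

- If the deck group is $\mathbb Z$, the Wang sequence embeds $\operatorname{coker}(g-1)$ in $H_j(E)$. Hence $b_j(E')\le(j+1)b_j(E)$.
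- If it is $\mathbb Z/\ell$ with $\ell\ne\operatorname{char}\Bbbk$, then $g$ acts trivially, and $b_j(E')=b_j(E)$.
- If $\ell=\operatorname{char}\Bbbk$, the local system $\Bbbk[\mathbb Z/\ell]$ has a filtration with $\ell$ trivial quotients. Hence $b_j(E')\le\ell\, b_j(E)$. ∎

Fix $d\ge2$, write $X'=X\langle d\rangle$, and form the homotopy pullbacks
$$B_d=X\times_{X[2d]}L(X[2d]),\qquad E_d=X'\times_{X'[2d]}L(X'[2d]).$$
The maps $LX\to B_d\to L(X[d])$ are isomorphisms on $\pi_1$. The homotopy fibres of $LX$ and $B_d$ over $L(X[d])$ are $LX'$ and $E_d$. We obtain a map of fibrations with simply connected bases,
$$\begin{array}{ccccc}\Phi_d&\longrightarrow&LX'&\longrightarrow&\widetilde{LX}\\ \Vert&&\downarrow&&\downarrow\\ \Phi_d&\longrightarrow&E_d&\longrightarrow&\widetilde{B_d}\end{array}\tag{2.3}$$
where $\Phi_d$ is the identity component of $\Omega L(X[d])$. Put
$$m_j=b_j(\Omega X')\quad(d\le j<2d),\qquad W_d(t)=\sum_{d\le j<2d}m_jt^j.$$

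**Lemma 2.3.**

(a) *We have $\log P_{\Phi_d}(t)\le CR_d(t)$ and $\log P_{\widetilde{B_d}}(t)\le\log P_X(t)+CR_{2d}(t)$.*

(b) *There is a family of classes in $H^*(E_d)$, with $m_j$ members in each degree $j\in[d,2d)$, whose square-free monomials pull back to linearly independent classes on $LX'$.*

(c) *We have $R_{2d}(t)-R_d(t)\le CW_d(t)$.*

*Proof.* (a) We have $\pi_j\Phi_d=\pi_{j+1}(X[d])\oplus\pi_{j+2}(X[d])$ for $j\ge1$. The space $\widetilde{B_d}$ fibres over $X$, with fibre the universal cover of $\Omega(X[2d])$. Apply Lemma 2.1.

(b) Since $X'$ is $d$-connected, pullback and cohomology suspension give isomorphisms
$$H^{j+1}(X'[2d])\cong H^{j+1}(X')\cong H^j(\Omega X')\qquad(d\le j<2d).$$
Choose a basis of the first group. Pull it back by the evaluation map $S^1\times L(X'[2d])\to X'[2d]$, integrate over $S^1$, and pull back to $E_d$.

The resulting classes restrict to a basis of $H^j(\Omega X')$. Since $\Omega X'$ is $(d-1)$-connected, it has no nonzero decomposable classes in degrees below $2d$. We can therefore choose these bases to consist of Borel generators. Their square-free monomials are independent on $\Omega X'$, and hence on $LX'$.

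(c) For $d<i\le2d$, the Freudenthal theorem gives $\pi_iX=\pi_i^sX'$. Also $b_{j+1}(X')=m_j$. This settles the rational case.

Over $\mathbb F_p$, let $\ell_a$ be the length of $\pi_a(\mathbb S/p)$, where $\mathbb S/p$ is the Moore spectrum. The group $\pi_i^sX'\otimes\mathbb F_p$ embeds in $\pi_i(X'\wedge\mathbb S/p)$. The Atiyah–Hirzebruch spectral sequence therefore gives
$$\dim(\pi_iX\otimes\mathbb F_p)\le\sum_{d<j\le i}m_{j-1}\,\ell_{i-j}.$$
The May spectral sequence has only $O(\log^2a)$ algebra generators in stems at most $a$. It follows that $\ell_a\le\exp(O(\log^3a))$, as observed by Burklund [Bu]. So $\sum\ell_at^a$ converges for $t<1$, and (c) follows. ∎

**Proof of Theorem 2.** The space $X$ is a retract of $LX$, and $P_{LX}\le P_XP_{\Omega X}$ coefficientwise. It remains to prove $\gamma(\Omega X)\le\gamma(LX)$.

Let $0<t<e^{-\gamma(LX)}$. By Lemma 2.2, $P_{\widetilde{LX}}(t)$ is finite. Lemma 2.3(b) and the top row of (2.3) give
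$$\prod_{d\le j<2d}(1+t^j)^{m_j}\le P_{LX'}(t)\le P_{\widetilde{LX}}(t)\,P_{\Phi_d}(t).$$
Take logarithms and use Lemma 2.3(a) and (c). This gives
$$R_{2d}(t)\le C\,(1+R_d(t))\qquad\text{for all }d\ge2.$$
So $R_d(t)$ is bounded by a polynomial in $d$, and $R_\infty(t')$ is finite for every $t'<t$. We have shown that
$$R_\infty(t)<\infty\qquad\text{for all }t<e^{-\gamma(LX)}.\tag{2.4}$$
By (2.2), $P_{\Omega X}(t)$ is finite for all such $t$. ∎

## 3. Existence of the limit

From now on $X$ is finite. Put $\alpha=\gamma(\Omega X)=\gamma(LX)$. This number is finite, because the Adams–Hilton model of $\Omega X$ can be taken to be a finitely generated tensor algebra.

**Proposition 3.1.** *Either $\beta_T(\Omega X)$ is bounded by a polynomial, or $\alpha>0$ and there is $\kappa>1$ with the following property. For every $\lambda<\alpha$ and all sufficiently large $K$, some integer $w\in[K,\kappa K]$ satisfies $q_w\ge e^{\lambda w}$.*

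Over $\mathbb Q$ this is known. There $q_w=\operatorname{rank}\pi_{w+1}X$, and by [FHT4] a rationally hyperbolic complex of dimension $n$ has $\alpha>0$ and
$$\sum_{i=k+2}^{k+n}\operatorname{rank}\pi_iX=e^{(\alpha+o(1))k}.$$
Over $\mathbb F_p$ we prove the proposition in Sections 4 and 5.

**Proof of Theorem 1.** We have $\beta_T(LX)\le C\beta_T(\Omega X)$. So the first alternative of Proposition 3.1 gives all the assertions. Assume the second. It suffices to prove
$$\liminf_{T\to\infty}\frac{\log\beta_T(LX)}T\ge\alpha.$$

*Step 1: parameters.* Fix $0<\eta_0<\alpha/2$ and $0<\delta<1/20$. Put $\eta_1=\eta_0/(4\kappa)$. Constants may depend on these choices, and $T$ is large.

Apply Proposition 3.1 with $\lambda=\alpha-\delta\eta_1$ and $K=\lceil(\log T)/\eta_0\rceil$ to obtain $w$. Choose $d$ with $w+1\le2d\le w+2$. Define $\eta,t,u$ by
$$T=e^{2(1+2\delta)\eta d},\qquad t=e^{-\alpha+\eta},\qquad u=e^{-\alpha+3\eta/2}.$$
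Then $\eta_1\le\eta\le\eta_0$. So $t$ and $u$ stay in a compact subset of $(0,1)$, and $d$ is comparable to $\log T$.

By (2.4), $R_\infty(e^{-\alpha-\delta\eta_1})$ is finite. Hence
$$R_{2d}(t)\le Ce^{2(1+\delta)\eta d},\qquad R_d(t)\le R_d(u)\le Ce^{(3/2+\delta)\eta d}.$$
Both bounds are $o(T)$. By Lemma 2.3(a),
$$P_{\widetilde{B_d}}(t)\le e^{o(T)},\qquad P_{\Phi_d}(u)\le e^{o(T)}.\tag{3.1}$$
On the other hand, (2.2) gives $R_{2d}(t)\ge c\,q_wt^w\ge c\,e^{2(1-\delta)\eta d}$, which dominates $R_d(t)$. By Lemma 2.3(c),
$$W_d(t)\ge c\,e^{2(1-\delta)\eta d}\ge Te^{-7\delta\eta d}.$$

*Step 2: many classes on $E_d$.* Choose $j\in[d,2d)$ with $m_jt^j\ge W_d(t)/d$. Put $\nu=\lfloor T/j\rfloor$ and $T'=\nu j$. Since $\nu d\le T$, we have
$$m_j/\nu\ge t^{-j}e^{-7\delta\eta d}\ge1.$$
Let $V\subset H^{T'}(E_d)$ be the span of the products of $\nu$ distinct classes of degree $j$ from Lemma 2.3(b). Then $V$ injects into $H^{T'}(LX')$, and
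$$\dim V=\binom{m_j}{\nu}\ge(m_j/\nu)^\nu\ge t^{-T'}e^{-7\delta\eta T}.\tag{3.2}$$

*Step 3: most of these classes have high Serre filtration.* Put $a=T'-16\delta T$. Consider the classes in $H^{T'}(E_d)$ of Serre filtration at least $a$ for the bottom row of (2.3). By (3.1), they form a subspace of codimension at most
$$\sum_{i<a}b_i(\widetilde{B_d})\,b_{T'-i}(\Phi_d)\le e^{o(T)}\sum_{0\le i<a}t^{-i}u^{-(T'-i)}\le t^{-T'}e^{-8\delta\eta T+o(T)}.$$
By (3.2), this is less than $\frac12\dim V$. So a subspace of $V$ of at least half its dimension has filtration at least $a$.

The map (2.3) preserves Serre filtrations and is injective on $V$. Therefore
$$\sum_{a\le i\le T'}b_i(\widetilde{LX})\,b_{T'-i}(\Phi_d)\ge\tfrac12\,t^{-T'}e^{-7\delta\eta T}.$$
By (3.1), $b_{T'-i}(\Phi_d)\le e^{o(T)}t^{-(T'-i)}$. Using Lemma 2.2, we find $i$ with $(1-17\delta)T\le i\le T$ and $b_i(LX)\ge t^{-i}e^{-8\delta\eta T}$. Thus
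$$\liminf_{T\to\infty}\frac{\log\beta_T(LX)}T\ge(\alpha-\eta_0)(1-17\delta)-8\delta\eta_0 .$$
Let $\eta_0$ and $\delta$ tend to zero. ∎

## 4. The Hopf algebra $H_*(\Omega X;\mathbb F_p)$

In Sections 4 and 5, $\Bbbk=\mathbb F_p$, and $n\ge2$ is an integer with $\dim X\le n$. Let $\mathfrak g$ be the graded Lie algebra of primitive elements of $H_*(\Omega X)$, so that $\dim\mathfrak g_w=q_w$. Put
$$\mathfrak g^{(1)}=\mathfrak g,\qquad \mathfrak g^{(j+1)}=[\mathfrak g,\mathfrak g^{(j)}],\qquad s_w=\dim\mathfrak g^{(n+1)}_w.$$

**Lemma 4.1.** *Let $\varpi\ge n$ be a power of $p$. Then $y^\varpi=0$ for every homogeneous $y\in H^*(\Omega X)$ of positive degree.*

*Proof.* The Eilenberg–Moore filtration of $H^*(\Omega X)$ is an increasing filtration by modules over the Steenrod algebra [Re]. Its $s$-th quotient is a subquotient of $(\Sigma^{-1}\widetilde H^*X)^{\otimes s}$, so it lies in degrees from $s$ to $(n-1)s$.

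A class $y$ of degree $d$ therefore lies in the $d$-th stage, and this stage vanishes above degree $(n-1)d$. If $d$ is even or $p=2$, then $y^\varpi$ is a Steenrod operation on $y$, so it vanishes. Otherwise $y^2=0$. ∎

The *depth* of a connected cocommutative Hopf algebra $\Gamma$ of finite type is the least $m$ with $\operatorname{Ext}^m_\Gamma(\Bbbk,\Gamma)\ne0$. Equivalently, it is the least $m$ with $\operatorname{Tor}^\Gamma_m(\Gamma^\vee,\Bbbk)\ne0$, where $\Gamma^\vee$ is the graded dual. We use the following results [FHLT, FHT2].

- $H_*(\Omega X)$ has finite depth.
- A normal Hopf subalgebra of a Hopf algebra of finite depth has finite depth.
- A Hopf algebra of depth zero is finite-dimensional.
- A commutative Hopf algebra of finite depth is finitely generated.

Also, $\Gamma$ is free over each Hopf subalgebra $\Gamma'$ [MM]. So, as a $\Gamma'$-module, $\Gamma^\vee$ is a direct sum of shifted copies of $\Gamma'^\vee$.

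The next lemma is a mod $p$ analogue of a result in [FHT3].

**Lemma 4.2.** *There are homogeneous $a_1,\dots,a_r\in\mathfrak g$ whose common centralizer $Z\subset\mathfrak g$ satisfies*
$$\sup_D\sum_{D\le w<2D}\dim Z_w<\infty.$$

*Proof.* The subalgebra $U$ generated by $\mathfrak g$ is a normal Hopf subalgebra. So $\operatorname{Tor}^U_m(U^\vee,\Bbbk)\neq0$ for some $m$. A cycle in the bar complex involves only finitely many elements of $U$. Hence some $a_1,\dots,a_r\in\mathfrak g$ generate a Hopf subalgebra $U_0$ for which the map
$$\operatorname{Tor}_m^{U_0}(U^\vee,\Bbbk)\to\operatorname{Tor}_m^U(U^\vee,\Bbbk)$$
is nonzero. In particular $U_0$ has finite depth.

Let $U_1$ be the Hopf subalgebra generated by $Z$. It commutes with $U_0$. Put $U_2=U_0\cap U_1$ and $\Gamma=U_0U_1$. Then $U_2$ is central in $\Gamma$, and the Hopf quotient $\overline\Gamma=\Gamma/\!/U_0$ equals $U_1/\!/U_2$. Since $U^\vee$ is a sum of copies of $\Gamma^\vee$, the map
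$$\operatorname{Tor}^{U_0}_m(\Gamma^\vee,\Bbbk)\to\operatorname{Tor}^\Gamma_m(\Gamma^\vee,\Bbbk)\tag{4.1}$$
is nonzero.

Lift a basis of $\overline\Gamma$ to $U_1$. The lifts form a basis of $U_1$ over $U_2$, and a basis of $\Gamma$ over $U_0$. In this basis $U_1$ acts on $\Gamma$ by matrices with entries in $U_2$. Central elements of $U_0$ of positive degree act as zero on $\operatorname{Tor}^{U_0}(-,\Bbbk)$. So the source of (4.1) is the $\overline\Gamma$-module
$$\operatorname{Tor}^{U_0}_m(U_0^\vee,\Bbbk)\otimes\overline\Gamma^\vee.$$
The map (4.1) factors through the $\overline\Gamma$-coinvariants. Hence $\overline\Gamma^\vee\otimes_{\overline\Gamma}\Bbbk\ne0$. Thus $\overline\Gamma$ has depth zero and is finite-dimensional. It follows that $Z\cap U_2$ has finite codimension in $Z$.

The Hopf subalgebra generated by $Z\cap U_2$ is central in $U_0$, so it is generated by finitely many primitive elements. By [MM, Theorem 6.11], its primitives are spanned by these elements and their iterated $p$-th powers. Each generator contributes at most one element to each range $[D,2D)$. ∎

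The map $z\mapsto([a_i,z])_i$ sends $\mathfrak g^{(j)}$ to $(\mathfrak g^{(j+1)})^r$, and its kernel lies in $Z$. Apply this $n$ times. With $c_0=n\max_i|a_i|$, we obtain
$$q_w\le C\sum_{a=0}^{c_0}\big(s_{w+a}+\dim Z_{w+a}\big).\tag{4.2}$$

## 5. The dichotomy in characteristic $p$

### 5.1. Filtered algebras

We work in the derived $\infty$-category of $\Bbbk$, with cohomological grading. Tensor products are derived, and "algebra" means $E_\infty$-algebra [Lu].

A filtered object $Y$ is a sequence $\cdots\to F_wY\to F_{w+1}Y\to\cdots$, and we call $w$ the *weight*. Filtered objects are tensored by Day convolution. The associated graded $\operatorname{gr}Y$ and the colimit $|Y|$ are symmetric monoidal functors that preserve colimits.

Define $Y(a)$ by $F_w(Y(a))=F_{w-a}Y$. For a complex $V$, let $V(a)$ be the filtered object equal to $V$ in weights at least $a$, and zero in lower weights. We have
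$$\operatorname{Map}(Y,V(a))\simeq\operatorname{Map}(|Y|/F_{a-1}Y,\,V).\tag{5.1}$$

Say that $Y$ has *excess at most $s$* if $H^j(F_wY)=0$ whenever $j>w+s$. All our objects vanish in sufficiently low weights, so this can be checked on $\operatorname{gr}Y$. The condition is preserved by colimits and extensions. Excess bounds add under tensor products.

An augmented filtered algebra $B$ is *connected* if its augmentation ideal $I$ vanishes in weights at most $0$. Write $QB$ for its derived indecomposables. The functor $Q$ preserves colimits, and it commutes with $\operatorname{gr}$ and with base change.

We use the standard tower $I=I^1\leftarrow I^2\leftarrow\cdots$, where $I^i=\mathrm{Com}^{\ge i}\circ_{\mathrm{Com}}I$ (see [KP]). It has the following properties.

- $I^i/I^{i+1}\simeq\operatorname{Sym}^iQB=((QB)^{\otimes i})_{h\Sigma_i}$.
- Multiplication lifts to a map $I^{\otimes i}\to I^i$, which induces the projection $(QB)^{\otimes i}\to\operatorname{Sym}^iQB$.
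- If $I$ vanishes in weights below $D$, then $I^i$ vanishes in weights below $iD$.

For connected $B$ the tower is thus finite in each weight. Consequently, if $QB$ has excess at most $0$, then so does $B$. If $QB$ vanishes in weights below $D$, then so does $I$.

### 5.2. A filtered cochain algebra

For a space $Y$ of finite type, let $\mathcal C(Y)$ be the filtered algebra with $F_w\mathcal C(Y)=\tau^{\le w}C^*(Y)$. As a filtered object,
$$\mathcal C(Y)\simeq\bigoplus_wH^w(Y)(w)[-w]\simeq\prod_wH^w(Y)(w)[-w].\tag{5.2}$$
The Künneth theorem gives $\mathcal C(Y\times Y')\simeq\mathcal C(Y)\otimes\mathcal C(Y')$.

Graded objects whose weight $w$ part lies in degree $w$ form the ordinary symmetric monoidal category of graded vector spaces. Therefore $\operatorname{gr}\mathcal C(Y)$ is the ordinary graded-commutative algebra $H^*(Y)$.

Let $G$ be a topological group model of $\Omega X$, and let $B_\bullet G$ be its nerve. Put
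$$O=\mathcal C(G),\qquad A=\operatorname{Tot}\mathcal C(B_\bullet G).$$
Both algebras are connected. The cofibre of $F_wA\to C^*(X)$ has cohomology only in degrees above $w$. Hence $|A|\simeq C^*(X)$.

The universal bundle $G\to E_\bullet G\to B_\bullet G$ gives an equivalence of algebras
$$\Bbbk\otimes_A\Bbbk\simeq O,\qquad\text{and hence}\qquad QA\simeq QO[-1].\tag{5.3}$$
Indeed, $\operatorname{Tot}\mathcal C(E_\bullet G)\simeq\Bbbk$ by the extra degeneracy, and this defines the map. On associated gradeds, $\operatorname{gr}A$ is the cobar construction of the connected coalgebra $H^*(G)$, and the map is the usual bar–cobar equivalence.

**Lemma 5.1.** *Let $N$ be a filtered $A$-module such that $N\otimes_A\Bbbk$ has excess at most $0$. Then the map $H^j(F_wN)\to H^j(F_{w+n}N)$ is zero for $j>w+n$.*

*Proof.* Let $\widehat A=C^*(X)(0)$, and let $J$ be the fibre of the algebra map $A\to\widehat A$. The skeleta of $X$ give a finite filtration of the $A$-module $\widehat A$. Its quotients are finite sums of copies of $\Bbbk[-i]$, for $0\le i\le n$.

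By (5.3), the object $\overline J=\Bbbk\otimes_AJ$ therefore has excess at most $n+1$. Also $|\overline J|=0$. So for every $w$, (5.1) gives
$$\operatorname{Map}_A\big(J,\Bbbk(w-n)[-w]\big)\simeq\operatorname{Map}\big((F_{w-n-1}\overline J)[1],\Bbbk[-w]\big).$$
This space is contractible, because $(F_{w-n-1}\overline J)[1]$ has cohomology only in degrees at most $w-1$.

The algebra map $A\to\mathcal C(B_rG)$ factors through $\mathcal C(B_0G)=\Bbbk$. By (5.2), it follows that $\operatorname{Map}_A(J,\mathcal C(B_rG)(-n))$ is contractible for all $r$. Totalizing, we see that $\operatorname{Map}_A(J,A(-n))$ is contractible.

Thus the canonical map $A\to A(-n)$ factors through $\widehat A$ as a map of $A$-modules. Consequently $N\to N(-n)$ factors through $N\otimes_A\widehat A$, which has excess at most $n$. ∎

### 5.3. The indecomposables

For a class in $H^j(\operatorname{gr}_wQO)$, call $w-j$ its *defect*. Put
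$$v_w=\sum_{h=0}^n\dim H^{w-h}(\operatorname{gr}_wQO).$$

**Lemma 5.2.**

(a) *$QO$ has excess at most $0$, and $H^w(F_wQO)=H^w(\operatorname{gr}_wQO)=\mathfrak g_w^\vee$.*

(b) *We have $v_w\le C\sum_j q_{w/j}$, where $j$ runs over the divisors of $w$ with $j\le(n+1)\varpi$.*

(c) *The map $H^w(F_wQO)\to H^w(F_{w+n}QO)$ has rank at least $s_w$.*

*Proof.* Write $H^*(G)=\bigotimes_yS_y$, where $S_y$ is generated by the Borel generator $y$. Then
$$\operatorname{gr}QO=\bigoplus_yQS_y.$$
By Lemma 4.1, $\dim S_y\le\varpi$.

Filter the operadic bar construction for $QS_y$ by the number of inputs. The quotients are
$$(\Pi_i\otimes\overline S_y^{\,\otimes i})_{h\Sigma_i},\qquad i\ge1.$$
Here $\overline S_y$ is the augmentation ideal, and $\Pi_i$ is the arity $i$ part of the bar construction of the commutative operad. The homology of $\Pi_i$ has dimension $(i-1)!$ and lies in homological degree $i-1$ [Fr].

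So all defects are nonnegative, and only the terms with $i\le n+1$ contribute in defect at most $n$. Their contribution has dimension bounded in terms of $n$ and $\varpi$. It lies in weights $j|y|$ with $j\le(n+1)\varpi$. In defect zero we obtain the ordinary indecomposables. This proves (a) and (b).

For (c), we show that the adjoint action of $\mathfrak g$ kills all classes of positive defect.

*The adjoint action.* The map $(g,x)\mapsto(g,gxg^{-1})$ induces an automorphism of the augmented $O$-algebra $O\otimes O$. Passing to indecomposables over $O$ gives an automorphism of $O\otimes QO$, and hence a map $QO\to O\otimes QO$.

By (5.2), an element $b\in\mathfrak g_r$ defines a filtered map $O\to\Bbbk(r)[-r]$. Composing, we obtain a filtered map
$$\theta_b:QO\to QO(r)[-r].$$

To identify $\operatorname{gr}\theta_b$, let $\partial$ be any derivation of $H^*(G)$ of degree $-r$ that preserves the augmentation ideal. Let $\epsilon$ have degree and weight $r$, with $\epsilon^2=0$. The automorphism $1+\epsilon\partial$ of $\Bbbk[\epsilon]\otimes H^*(G)$ induces an automorphism $1+\epsilon\mathcal L_\partial$ of $\Bbbk[\epsilon]\otimes H^*(\operatorname{gr}QO)$. By functoriality, $\mathcal L_{\partial+\partial'}=\mathcal L_\partial+\mathcal L_{\partial'}$.

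Since $b$ is primitive, it defines an algebra map $H^*(G)\to\Bbbk[\epsilon]$. Base change along this map shows that, up to sign, $\theta_b$ acts on $H^*(\operatorname{gr}QO)$ as $\mathcal L_\partial$, where $\partial$ is dual to $\operatorname{ad}b$. In defect zero this action is the dual of $\operatorname{ad}b:\mathfrak g\to\mathfrak g$.

*Vanishing in positive defect.* To study a given weight, we may discard all Borel generators of larger degree. Give each remaining generator $y$ its own multidegree $\mathbf e_y$. By the description above, $H^*(\operatorname{gr}QO)$ is supported in the multidegrees $j\mathbf e_y$. Classes of positive defect have $j\ge2$.

Split $\partial$ into multihomogeneous components, each of which is a derivation. Since $\partial$ lowers degree and preserves the augmentation ideal, each nonzero component has multidegree $\mu-\mathbf e_y$ for some $y$. Here $\mu$ is nonzero, has nonnegative entries, and does not involve $y$.

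The construction of $\mathcal L$ applies equally to multigraded objects, so the operator induced by this component has the same multidegree. It sends multidegree $j\mathbf e_{y'}$ to $j\mathbf e_{y'}-\mathbf e_y+\mu$. If $y'\ne y$, the latter has a negative entry. If $y'=y$ and $j\ge2$, it involves at least two generators. In both cases the target group is zero. So $\theta_b$ kills all classes of positive defect.

*Conclusion.* Put
$$K_i^w=\ker\big(H^w(F_wQO)\to H^w(F_{w+i}QO)\big).$$
Let $x\in K^w_i$ with $i\ge1$. Its image in $H^w(F_{w+i-1}QO)$ is the boundary of a class in $H^{w-1}(\operatorname{gr}_{w+i}QO)$. That class has positive defect, so $\theta_b$ kills it. Therefore $\theta_bK_i^w\subset K_{i-1}^{w-r}$.

Since $K_0^w=0$, every composite of $n$ operators $\theta_b$ kills $K_n^w$. This says that $K_n^w\subset\mathfrak g_w^\vee$ annihilates $\mathfrak g^{(n+1)}_w$, which proves (c). ∎

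### 5.4. Counting products

For a sequence $f=(f_w)$, an integer $D\ge1$ and $0<t\le1$, put
$$f_t[D]=\sum_{D\le w<2D}f_wt^w.$$
Also put
$$M_t(K)=\max_{D\le K}q_t[D].$$

**Lemma 5.3.** *For every $t_0\in(0,1)$ there is $C$ such that, for all $D\ge1$ and $t\in[t_0,1]$,*
$$s_t[D]^{\,n+1}\le C\,\big(1+M_t(2(n+1)D)\big)^n .$$

*Proof.* *Step 1: algebraic covers.* We define connected $A$-algebras $A_D$ whose augmentation ideals $I_D$ vanish in weights below $D$. Start with $A_1=A$. Given $A_D$, put
$$A_{D+1}=A_D\otimes_{\operatorname{Sym}((F_DI_D)(D))}\Bbbk .$$
Since $F_DI_D\simeq F_DQA_D$ and $Q$ preserves pushouts, induction gives
$$F_wQA_D\simeq F_wQA/F_{D-1}QA\qquad(w\ge D-1),$$
and $QA_D$ vanishes in weights below $D$. Hence so does $I_D$.

By (5.3) and Lemma 5.2(a), both $QA$ and $QA_D$ have excess at most $1$. The object $Q(A_D\otimes_A\Bbbk)$ is the cofibre of $QA\to QA_D$. Its associated graded is the part of $\operatorname{gr}QO$ in weights below $D$. So $A_D\otimes_A\Bbbk$ has excess at most $0$, and Lemma 5.1 applies to $A_D$.

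Fix $D$, and write $I=I_D$ and $Q'=QA_D$.

*Step 2: independent products.* Let $D\le w<2D$. Then $F_wI\simeq F_wQ'$. Moreover $F_{D-1}QA$ has no cohomology above degree $D$. So the map $QA\to Q'$ is an isomorphism on $H^{w+1}$ in weights $w$ and $w+n$.

By Lemma 5.2(c), we can choose $s_w$ classes in $H^{w+1}(F_wI)$ whose images in $H^{w+1}(F_{w+n}Q')$ are independent. Do this for every $w\in[D,2D)$. Call the resulting classes $x_a$, and call their weights $w_a$.

Let $Y_a$ be the filtered object equal to $\Bbbk[-w_a-1]$ in weights $w_a,\dots,w_a+n$, with identity structure maps, and zero in other weights. Homotopy classes of maps $Q'\to Y_a$ correspond to linear forms on
$$H^{w_a+1}(F_{w_a+n}Q'/F_{w_a-1}Q')=H^{w_a+1}(F_{w_a+n}Q').$$
So there is a map $Q'\to\bigoplus_aY_a$ that sends each $x_a$ to the generator of $Y_a$.

Let $S$ be a set of $n+1$ distinct indices, of total weight $w=\sum_{a\in S}w_a$. Multiplication gives a class
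$$x_S\in H^{w+n+1}(F_wI^{n+1}).$$
For fixed $w$, the classes $x_S$ are linearly independent in $H^{w+n+1}(F_{w+n}I^{n+1})$. To see this, apply the composite
$$I^{n+1}\to\operatorname{Sym}^{n+1}Q'\to\operatorname{Sym}^{n+1}\Big(\bigoplus_aY_a\Big).$$
It sends $x_S$ to the generator of the direct summand $\bigotimes_{a\in S}Y_a$. In weights at most $w+n$, this summand agrees with $\Bbbk(w)[-w-n-1]$.

*Step 3: the products vanish in $I$.* By Lemma 5.1, each $x_S$ maps to zero in $H^{w+n+1}(F_{w+n}I)$. By the long exact sequence, the number $\nu_w$ of sets $S$ of weight $w$ satisfies
$$\nu_w\le\dim H^{w+n}\big(F_{w+n}(I/I^{n+1})\big)\le\sum_{i=1}^n\sum_{u=w}^{w+n}\dim H^{w+n}(\operatorname{gr}_u\operatorname{Sym}^iQ').$$
Weights $u<w$ do not contribute, because $\operatorname{Sym}^iQ'$ has excess at most $i\le n$.

We bound the last groups by the homotopy orbit spectral sequence. Consider a term of group homology degree $m$ whose $i$ tensor factors correspond, under (5.3), to classes of defects $h_1,\dots,h_i$. It has degree $u+i-\sum h_l-m$. If this degree equals $w+n$, then $\sum h_l+m\le n$, since $u\le w+n$.

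For any finite-dimensional $\Sigma_i$-module $V$ we have $\dim H_m(\Sigma_i;V)\le(i!)^m\dim V$. Therefore
$$\nu_w\le C\sum_{i=1}^n\ \sum_{\substack{u_1,\dots,u_i\ge D\\ w\le u_1+\dots+u_i\le w+n}}v_{u_1}\cdots v_{u_i}.\tag{5.4}$$

*Step 4: summation.* Multiply (5.4) by $t^w$ and sum over $w\le(n+1)(2D-1)$.

The left side becomes the elementary symmetric function of degree $n+1$ in the numbers $t^{w_a}$. These numbers lie in $[0,1]$ and have sum $s_t[D]$. So the left side is at least $(s_t[D]-n)^{n+1}/(n+1)!$ whenever $s_t[D]\ge n$.

The right side is at most
$$C\Big(1+\sum_{D\le u<2(n+1)D}v_ut^u\Big)^n.$$
By Lemma 5.2(b), the inner sum is at most $C\sum q_yt^y$, taken over the integers $y$ with
$$\frac{D}{(n+1)\varpi}\le y<2(n+1)D.$$
This range is covered by a bounded number of ranges $[D',2D')$ with $D'\le2(n+1)D$. The lemma follows. ∎

### 5.5. Proof of Proposition 3.1 over $\mathbb F_p$

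By (4.2) and Lemma 4.2,
$$q_t[D]\le C\Big(1+\max_{D\le D'\le D+c_0}s_t[D']\Big).$$
Combine this with Lemma 5.3, and put $\kappa_0=2(n+1)(1+c_0)$. We get
$$M_t(K)^{n+1}\le C\big(1+M_t(\kappa_0K)\big)^n\qquad(t_0\le t\le1).$$
Here $C$ depends on $t_0$, but $\kappa_0$ does not. So there is $M_*=M_*(t_0)\ge1$ such that, for all $K$ and all $t\in[t_0,1]$,
$$M_t(K)\ge M_*\quad\Longrightarrow\quad M_t(\kappa_0K)\ge2M_t(K).\tag{5.5}$$

Suppose first that $M_1(K)$ is bounded. Then $H^*(\Omega X)$ has $O(\log T)$ generators in degrees at most $T$. By Lemma 4.1, $\beta_T(\Omega X)\le\varpi^{O(\log T)}$, which is a polynomial bound.

Suppose instead that $M_1(K)$ is unbounded. Choose $K$ with $M_1(K)>M_*(1/2)$. By continuity, $M_t(K)>M_*(1/2)$ for some $t\in(1/2,1)$. By (5.5), $M_t$ is unbounded, so $\sum q_wt^w$ diverges. By (2.1), $\alpha>0$.

Finally let $\lambda<\alpha$. Choose $t<1$ with $e^{-\alpha}<t<e^{-\lambda}$. The series $\sum q_wz^w$ has radius of convergence $e^{-\alpha}$, so $M_t$ is unbounded. By (5.5), $M_t(\kappa_0K)>M_t(K)\ge1$ for all large $K$.

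Hence $q_t[D]\ge1$ for some $D\in(K,\kappa_0K]$. So some $w\in[D,2D)$ satisfies $q_w\ge t^{-w}/w$, and this is at least $e^{\lambda w}$ when $K$ is large. The proposition follows with $\kappa=2\kappa_0$. ∎

This completes the proof of Theorem 1.

## 6. Proof of Corollary 3

**Part 1.** By Theorem 1, $\beta_T(LM)\ge e^{cT}$ for some $c>0$ and all large $T$.

Realize the contact form on the boundary of a fibrewise starshaped domain $W\subset T^*M$. Choose a Riemannian metric whose unit disc bundle $D^*M$ contains $W$ in its interior. By Gromov's theorem [Gr], there is $C$ such that all classes in $H_{\le T}(LM)$ are carried by loops of length less than $CT$.

The filtered Viterbo isomorphism [CHO, §5 and Appendix A], with the local system described there, identifies $H_*(LM;\Bbbk)$ with symplectic homology $SH_*(D^*M)$. It places these classes in the image of $SH_*^{<CT}(D^*M)$. The transfer map $SH_*(D^*M)\to SH_*(W)$ is an isomorphism and respects the action filtrations. Therefore
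$$\dim SH_*^{<CT}(W)\ge\beta_T(LM).$$

By nondegeneracy, the left side is at most $\dim H_*(M)$ plus twice the number of closed Reeb orbits of period less than $CT$. Periods are bounded below by a positive constant, so each simple orbit has $O(T)$ iterates in this range. The claim follows.

**Part 2.** Suppose that $H^*(M;\Bbbk)$ has one generator. Then $\operatorname{Tor}^{H^*(M)}(\Bbbk,\Bbbk)$ has bounded dimensions in each total degree. The Eilenberg–Moore and Serre spectral sequences show that the $b_i(LM)$ are bounded.

Suppose that at least two generators are needed. In characteristic zero the $b_i(LM)$ are unbounded by [VS]. In characteristic $p$, Jones and McCleary prove that they are unbounded if $H_*(\Omega M;\mathbb F_p)$ has polynomial growth [JM, Theorem 1.2 and its proof]. In the remaining case $\beta_T(LM)$ grows exponentially by Theorem 1.

**Part 3.** The Gromoll–Meyer theorem [GM], extended to Finsler metrics in [Ma], gives infinitely many closed geodesics whenever the $b_i(LM)$ are unbounded over some field. By part 2 it applies unless $H^*(M;\Bbbk)$ has one generator for every $\Bbbk$.

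In that case each generator has degree at least two, so mod $p$ cohomology never occurs in two consecutive degrees. Hence $H^*(M;\mathbb Z)$ is torsion-free. It equals $\mathbb Z$ in degrees $0,d,\dots,md$, for some $d$ and $m$, and vanishes otherwise. Let $x$ generate $H^d(M;\mathbb Z)$. For $j\le m$ the class $x^j$ is nonzero modulo every prime, so it generates $H^{jd}(M;\mathbb Z)$. Thus $H^*(M;\mathbb Z)\cong\mathbb Z[x]/(x^{m+1})$. ∎
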